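\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The exponent of the Schur multiplier]{The power operation and the exponent of the Schur multiplier of a finite $p$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compare the exponent of a finite $p$-group $G$ with the exponent of its Schur multiplier $M(G)$. For every prime $p$ we show that the ratio $\exp M(G)/\exp G$ is unbounded, even among groups with two generators. This disproves the conjecture that $\exp M(G)$ divides $p\cdot\exp G$, and shows that Schur's exponent conjecture fails at every prime.

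The examples come from finite quotients of a surface group. They are found by treating the $p$-th power map as an operation, which resembles the squaring operation for groups generated by involutions.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finite group. Its \emph{Schur multiplier} is the finite abelian group $M(G)=H_2(G;\ZZ)$, which controls the central extensions and the projective representations of $G$ \cite{schur}. The \emph{exponent} $\exp G$ is the least common multiple of the orders of elements of $G$. We are interested in how large $\exp M(G)$ can be when $\exp G$ is given. By transfer to Sylow subgroups, this is a question about $p$-groups.

The assertion that $\exp M(G)$ divides $\exp G$ is traditionally called \emph{Schur's exponent conjecture}. It holds for powerful $p$-groups \cite{lubotzky-mann} and for many other classes, see \cite{moravec,thomas}. Bayes, Kautsky and Wamsley \cite{bkw} found a group of exponent $4$ whose multiplier has exponent $8$. For odd primes the question stayed open until Vaughan-Lee \cite{vl1} found, by computer, groups of exponents $5$ and $9$ whose multipliers have exponents $25$ and $27$. In the other direction, Moravec \cite{moravec} deduced from the solution of the restricted Burnside problem that $\exp M(G)$ is bounded in terms of $\exp G$. For bounds involving the nilpotency class, see \cite{sambonet}. Two corrected forms of Schur's conjecture have been proposed (see \cite{thomas,vl1}). The first is that
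\begin{equation}\label{eq:conjecture}
\exp M(G)\ \text{ divides }\ p\cdot\exp G\quad\text{for every finite $p$-group }G,
\end{equation}
and the second is that $\exp M(G)$ divides $(\exp G)^2$. All earlier examples known to us satisfy \eqref{eq:conjecture}.

We show that \eqref{eq:conjecture} is false for every prime, and remains false if the factor $p$ is replaced with any constant. By Theorem \ref{t:main}, for each $s\geq 1$ and each sufficiently large power $q$ of $p$ there is a finite $p$-group $G$ such that
$$\exp G=q,\qquad \exp M(G)\geq p^s q.$$
The ratio of the two exponents is also unbounded among groups with two generators, and among groups generated by elements of order $p$ (Corollary \ref{c:generators}). No machine computation is used. In our construction $q$ is much larger than $p^s$, so it does not decide whether $\exp M(G)$ always divides $(\exp G)^2$.

The method has a parallel in the work of Vylegzhanin and Veryovkin \cite{vv} on right-angled Coxeter groups. For a group generated by involutions, they turn squaring into an operation $h$ on the lower central quotients. This operation is linear in degrees $\geq2$, and on a nested commutator it acts as a repeated bracket \cite[Theorem 3.5, Lemma 3.8]{vv}. (Power operations on filtered groups go back to Lazard \cite{lazard}.) We use the analogues of these two properties for $p$-th powers. The first lets us read a group element from its high powers by means of what we call \emph{power functions}. A group generated by two elements of order $p$, which is infinite dihedral for $p=2$, provides a way to multiply such functions (Proposition \ref{p:cutoff}). The second property shows that on a surface group they separate conjugate elements (Proposition \ref{p:separation}). In Section \ref{sec:pairing} we combine these facts to solve a congruence modulo $p^s$, and in Section \ref{sec:multipliers} we turn the solution into a central extension.

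Two further ingredients have precedents. The defining relation of the surface group of genus two already occurs in the examples of \cite{vl1}. Homogeneous polynomials on the mod $p$ homology of a free group were realised through $p^k$-th powers by Malestein and Putman \cite{malestein-putman}, and Klukowski \cite{klukowski} adapted their method to closed surfaces. Our Corollary \ref{c:homogeneous} is a version of that idea which can be iterated.

\section{Preliminaries}
\subsection{Notation and central extensions}
We fix a prime $p$. The letters $q$ and $Q$ always denote powers of $p$, and $\ZZ_p$ is the ring of $p$-adic integers. For group elements $g,k$ we write $g^k=k^{-1}gk$ and $[g,k]=g^{-1}g^k$. Homomorphisms of pro-$p$ groups are continuous, $\langle\,\cdots\rangle$ is the closed subgroup generated by the given elements, and $\Phi(U)$ is the Frattini subgroup of $U$. In an associative algebra, $(\ad x)y=xy-yx$.

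The five-term exact sequence in homology gives the following standard fact.

\begin{proposition}[{see \cite[\S VII.6]{brown}}]\label{p:stem}
If $Z$ is a central subgroup of a finite group $E$ and $Z\subset[E,E]$, then $Z$ is a quotient of $M(E/Z)$.\qed
\end{proposition}

\subsection{Surface groups}
Throughout the paper, $\Gamma$ is the pro-$p$ completion of the group with generators $a_1,b_1,a_2,b_2$ and the single relation
$$[a_1,b_1][a_2,b_2]=1,$$
that is, of the fundamental group of a closed oriented surface of genus two.

An open subgroup $U\subset\Gamma$ corresponds to a covering surface $\Sigma_U$ of genus $m=1+[\Gamma:U]\geq2$, and is the pro-$p$ completion of $\pi_1(\Sigma_U)$. So the abelianisation of $U$ is $\ZZ_p^{2m}$. In particular, $[U:\Phi(U)]\geq p^4$, and every homomorphism $U\to\FF_p$ lifts to a homomorphism $U\to\ZZ_p$.

Homomorphisms $\ell,\ell':U\to\ZZ_p$ are classes in $H^1(\Sigma_U;\ZZ_p)$. Denote by $(\ell,\ell')_U\in\ZZ_p$ the value of their cup product on the fundamental class. For an open subgroup $S\subset U$, the covering $\Sigma_S\to\Sigma_U$ has degree $[U:S]$, hence
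\begin{equation}\label{eq:degree}
(\ell|_S,\ell'|_S)_S=[U:S]\cdot(\ell,\ell')_U.
\end{equation}

\begin{lemma}\label{l:lifting}
Let $\pi:W\to\FF_p^2$ be an epimorphism of pro-$p$ groups. If $(\ell,\ell')_U$ is divisible by $p$, then there is a homomorphism $\rho:U\to W$ such that the two components of $\pi\circ\rho$ are the reductions of $\ell$ and $\ell'$ modulo $p$.
\end{lemma}
\begin{proof}
The two reductions lie in a Lagrangian subspace of $H^1(\Sigma_U;\FF_p)$. The group $\mathrm{Sp}_{2m}(\FF_p)$ is transitive on Lagrangian subspaces, and the mapping class group of $\Sigma_U$ maps onto it \cite[Chapter 6]{farb-margalit}. So $\pi_1(\Sigma_U)$ has generators $\alpha_i,\beta_i$ with the single relation $\prod_i[\alpha_i,\beta_i]=1$, such that $\ell(\beta_i)\equiv\ell'(\beta_i)\equiv0\pmod p$ for all $i$. Put $\rho(\beta_i)=1$, and let $\rho(\alpha_i)$ be any element with the required image under $\pi$.
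\end{proof}

\subsection{The graded algebra associated with a surface group}
Let $U\subset\Gamma$ be open, and let $I$ be the augmentation ideal of the completed group algebra $\FF_p[[U]]$. The ideals $I^n$ are open and form a base of neighbourhoods of zero. Consider the graded algebra
$$A(U):=\bigoplus_{n\geq0}A_n(U),\qquad A_n(U):=I^n/I^{n+1}.$$
The map $g\mapsto g-1$ identifies $U/\Phi(U)$ with $A_1(U)$.

\begin{proposition}[{\cite{labute}, see also \cite{forre}}]\label{p:labute}
For a symplectic basis $X_1,Y_1,\dots,X_m,Y_m$ of $U/\Phi(U)=H_1(\Sigma_U;\FF_p)$, the algebra $A(U)$ is the quotient of the free associative $\FF_p$-algebra on this basis by the single relation $\sum_i(X_iY_i-Y_iX_i)=0$.\qed
\end{proposition}

\begin{lemma}\label{l:ad}
Let $X\in A_1(U)$ be nonzero. If $\xi\in A(U)$ does not belong to $\FF_p[X]$, then neither does $(\ad X)\xi$.
\end{lemma}
\begin{proof}
Choose a symplectic basis with $X_1=X$. Order the words by length and then lexicographically, with $Y_2$ as the largest letter. The leading word of the relation is $Y_2X_2$, and it does not overlap itself. By the diamond lemma \cite{bergman}, the words without the subword $Y_2X_2$ form a basis of $A(U)$.

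Every basis word other than a power of $X$ is uniquely written as $X^iwX^j$, where $w$ is a nonempty basis word which neither begins nor ends with $X$. All words of this form are basis words. Hence $A(U)=\FF_p[X]\oplus A'$, where $A'$ is a free module over the polynomial ring $\FF_p[T_1,T_2]$, and $T_1,T_2$ act as the left and right multiplications by $X$. The operator $\ad X$ vanishes on $\FF_p[X]$. On $A'$ it is the multiplication by $T_1-T_2$, which is injective.
\end{proof}

\section{Properties of power functions}
\subsection{General properties}
\begin{definition}
A \emph{power function of level $q$} is a continuous map $f:\Gamma\to\ZZ_p$ which satisfies two conditions:
\begin{itemize}
\item $f(g^n)=nf(g)$ for all $g\in\Gamma$ and $n\in\ZZ$;
\item $f$ is a homomorphism on some open subgroup which contains the $q$-th powers of all elements of $\Gamma$.
\end{itemize}
Denote by $\PP_q$ the set of reductions modulo $p$ of such functions. Then $\PP_q\subset\PP_{pq}$, and we put $\PP:=\bigcup_q\PP_q$.
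\end{definition}

Power functions of level $q$ form a $\ZZ_p$-module which contains all homomorphisms $\Gamma\to\ZZ_p$. Together with $f$, this module contains the conjugate functions $g\mapsto f(g^k)$, $k\in\Gamma$. It also contains $f/p^s$ if all values of $f$ are divisible by $p^s$. In particular, $\PP$ is a conjugation invariant vector space of locally constant functions $\Gamma\to\FF_p$.

\begin{lemma}\label{l:levels}
\begin{enumerate}
\item For finitely many power functions $f_i$ of level $q$, there is an open normal subgroup $R\subset\Gamma$ which contains all $q$-th powers, and on which each $f_i/q$ is a homomorphism to $\ZZ_p$.
\item Let $U\subset\Gamma$ be an open subgroup containing all $q$-th powers, and let $\ell:U\to\FF_p$ be a homomorphism. Then the function $g\mapsto\ell(g^q)$ belongs to $\PP_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Let $U_i$ be the subgroup from the definition for $f_i$. The open subgroup $U_i\cap f_i^{-1}(q\ZZ_p)$ still contains all $q$-th powers, and so do its conjugates. Let $R$ be the intersection of all these conjugates for all $i$.

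2) Lift $\ell$ to a homomorphism $\widetilde\ell:U\to\ZZ_p$ and put $f(g):=\widetilde\ell(g^q)$. Then $f(g^n)=\widetilde\ell((g^q)^n)=nf(g)$, and $f=q\widetilde\ell$ on $U$.
\end{proof}

\subsection{A group generated by two elements of order $p$}
Let $\zeta$ be a primitive $p$-th root of unity and $\OO:=\ZZ_p[\zeta]$. Consider the pro-$p$ group
$$W:=\OO\rtimes\FF_p,\qquad(\alpha,i)(\beta,j)=(\alpha+\zeta^i\beta,\,i+j).$$
Since $\OO/(\zeta-1)=\FF_p$, we have an epimorphism
$$\pi:W\to\FF_p^2,\qquad\pi(\alpha,i)=(\alpha\bmod(\zeta-1),\,i).$$
All $p$-th powers in $W$ lie in the subgroup $\OO$. Indeed, $(\alpha,0)^p=(p\alpha,0)$, while $(\alpha,i)^p=1$ for $i\neq0$.

Choose a $\ZZ_p$-linear map $\lambda:\OO\to\ZZ_p$ which lifts the reduction $\OO\to\FF_p$, and define
\begin{equation}\label{eq:F}
F:W\to\ZZ_p,\quad F(w):=\frac{\lambda(w^p)}{p};\qquad
F(\alpha,i)=\begin{cases}\lambda(\alpha),&i=0;\\0,&i\neq0.\end{cases}
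\end{equation}
Then $F(w^n)=nF(w)$, and $F$ is a homomorphism on $\OO$.

\begin{remark}
The group $W$ is generated by the elements $(0,1)$ and $(1,1)$ of order $p$. For $n\geq2$, the $n$-th term of its lower central series is $(\zeta-1)^{n-1}\OO$. The $p$-th power map induces a linear bijection $h$ from the $n$-th lower central quotient to the $(n+p-1)$-st one. For $p=2$, the group $W$ is the completion of the right-angled Coxeter group $\ZZ/2*\ZZ/2$, and $h$ is the squaring operation of \cite{vv}. The function $F$ records the first $p$-th power, which is not linear. The higher powers are obtained from it by a linear injective operation, so they retain this information.
\end{remark}

\begin{proposition}\label{p:cutoff}
If $\psi,\psi'\in\PP_q$, then $\psi\cdot(1-(\psi')^{p-1})\in\PP_{p^2q}$.
\end{proposition}
\begin{proof}
Let $f,f'$ be power functions of level $q$ which reduce to $\psi,\psi'$. Take $R$ as in Lemma \ref{l:levels}(1), and put $S:=\Phi(R)$. The subgroup $S$ contains all $pq$-th powers. The homomorphisms $f/q,\,f'/q:R\to\ZZ_p$ map $S$ into $p\ZZ_p$, so $\ell:=f/(pq)$ and $\ell':=f'/(pq)$ are homomorphisms $S\to\ZZ_p$. By \eqref{eq:degree},
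$$(\ell,\ell')_S=\frac{[R:S]}{p^2}\cdot(f/q,\,f'/q)_R.$$
This number is divisible by $p$, since $[R:S]\geq p^4$. Let $\rho:S\to W$ be the homomorphism given by Lemma \ref{l:lifting}, and put
$$f''(g):=F(\rho(g^{pq})),\qquad g\in\Gamma.$$
Then $f''(g^n)=nf''(g)$. The open subgroup $\rho^{-1}(\OO)$ contains all $p^2q$-th powers, and on this subgroup $f''=pq\cdot\lambda\circ\rho$. So $f''$ is a power function of level $p^2q$.

Finally, $\ell(g^{pq})=f(g)$ and $\ell'(g^{pq})=f'(g)$, hence $\pi(\rho(g^{pq}))=(\psi(g),\psi'(g))$. By \eqref{eq:F}, the reduction of $f''(g)$ equals $\psi(g)$ if $\psi'(g)=0$, and is zero otherwise.
\end{proof}

For a finite-dimensional subspace $D\subset\PP$, consider the evaluation map
$$\iota:\Gamma\to D^*,\qquad\iota(g)(\psi):=\psi(g).$$
It satisfies $\iota(g^n)=n\,\iota(g)$.

\begin{corollary}\label{c:homogeneous}
Let $\Theta:D^*\to\FF_p$ be any function such that $\Theta(ax)=a\Theta(x)$ for all $a\in\FF_p$ and $x\in D^*$. Then $\Theta\circ\iota\in\PP$.
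\end{corollary}
\begin{proof}
Let $L\subset D^*$ be a line through the origin. Choose $\psi_0\in D$ which agrees with $\Theta$ as a function on $L$, and a basis $\psi_1,\dots,\psi_d$ of the annihilator of $L$ in $D$. Applying Proposition \ref{p:cutoff} $d$ times, we obtain
$$\psi_L:=\psi_0\prod_{i=1}^d(1-\psi_i^{p-1})\in\PP.$$
The value $\psi_L(g)$ is $\Theta(\iota(g))$ if $\iota(g)\in L$, and is zero otherwise. Since $\Theta(0)=0$, we have $\Theta\circ\iota=\sum_L\psi_L$.
\end{proof}

\subsection{Powers as repeated brackets}
In an associative $\FF_p$-algebra we have $\ad(x^Q)=(\ad x)^Q$. The next lemma uses this identity to show that a commutator is not lost when one of its entries is raised to a power.

\begin{lemma}\label{l:repeated}
Let $U\subset\Gamma$ be an open subgroup and $I\subset\FF_p[[U]]$ be the augmentation ideal. Suppose that $y\in U\setminus\Phi(U)$ and $w\in U\setminus\langle y\rangle$. Then there is a number $n$ such that
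$$y^Qw-wy^Q\notin I^{Q+n+1}\quad\text{for every power $Q$ of $p$}.$$
In particular, $w$ commutes with none of the elements $y^Q$.
\end{lemma}
\begin{proof}
Put $x:=y-1$. Its class $X\in A_1(U)$ is nonzero. The subalgebra $\FF_p[[x]]$ is the closed linear span of $\langle y\rangle$. It does not contain $w$, as one sees in a finite quotient of $U$ where $w$ is not a power of $y$. So there is a largest $n$ such that $w\in\FF_p[[x]]+I^n$. Write $w=\vartheta+\eta$ with $\vartheta\in\FF_p[[x]]$ and $\eta\in I^n$. By the choice of $n$, the class $\xi\in A_n(U)$ of $\eta$ is not in $\FF_p[X]$. Since $y^Q=1+x^Q$ commutes with $\vartheta$, we have
$$y^Qw-wy^Q=x^Q\eta-\eta x^Q=(\ad x)^Q\eta.$$
The class of this element in $A_{Q+n}(U)$ is $(\ad X)^Q\xi$. It is nonzero by Lemma \ref{l:ad}.
\end{proof}

\begin{corollary}\label{c:noncommuting}
Let $g,k\in\Gamma$, and suppose that $\langle g,k\rangle$ is not procyclic. Then, for every $q$, the elements $g^q$ and $(g^k)^q$ do not commute.
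\end{corollary}
\begin{proof}
In some finite quotient of $\Gamma$ the image of $\langle g,k\rangle$ is not cyclic. Let $U$ be the preimage of this image. Then the classes $X,K\in U/\Phi(U)$ of $g,k$ are linearly independent. The element $g':=g^k$ also has the class $X$.

Suppose that $g^q$ commutes with $(g')^q$. Lemma \ref{l:repeated} with $y=g'$ gives $g^q\in\langle g'\rangle$. So $g'$ commutes with $g^q$, and the same lemma with $y=g$ gives $g'\in\langle g\rangle$. Therefore the element
$$g'-g=k^{-1}(gk-kg)\in I^2$$
is a power series in $g-1$, and its class in $A_2(U)$ is a multiple of $X^2$. But this class is $(\ad X)K$, which contradicts Lemma \ref{l:ad}.
\end{proof}

\begin{proposition}\label{p:separation}
Let $g,k\in\Gamma$. Suppose that $\langle g,k\rangle$ is not procyclic, and that some function in $\PP$ is nonzero at $g$. Then $\psi(g^k)\neq\psi(g)$ for some $\psi\in\PP$.
\end{proposition}
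\begin{proof}
Let $f$ be a power function of level $q$ such that $f(g)$ is a unit, and take $R$ as in Lemma \ref{l:levels}(1). The elements $y:=g^q$ and $w:=(g^k)^q$ lie in $R$. The homomorphism $f/q:R\to\ZZ_p$ maps $y$ to a unit, so $y\notin\Phi(R)$. Also, $w\notin\langle y\rangle$ by Corollary \ref{c:noncommuting}. Let $I\subset\FF_p[[R]]$ be the augmentation ideal, take $n$ from Lemma \ref{l:repeated}, and choose $Q\geq n$. For $\delta:=y^Q-w^Q$ we obtain
$$\delta(w-1)-(w-1)\delta=y^Qw-wy^Q\notin I^{2Q+1}.$$
Hence $\delta\notin I^{2Q}$.

The open subgroup $U:=R\cap(1+I^Q)$ contains the $Q$-th powers of all elements of $R$, so it contains the $qQ$-th powers of all elements of $\Gamma$. The map
$$U\to I^Q/I^{2Q},\qquad r\mapsto r-1$$
is a homomorphism, and it takes different values at $y^Q$ and $w^Q$. Composing it with a suitable linear form, we get a homomorphism $\ell:U\to\FF_p$ such that $\ell(g^{qQ})\neq\ell((g^k)^{qQ})$. Now apply Lemma \ref{l:levels}(2).
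\end{proof}

\section{The commutator pairing as a coboundary}\label{sec:pairing}
Let $u,v:\Gamma\to\ZZ_p$ be the homomorphisms given by the exponent sums of $a_1$ and $b_1$, respectively. Consider the alternating pairing
$$\omega:\Gamma\times\Gamma\to\ZZ_p,\qquad\omega(g,k):=u(g)v(k)-u(k)v(g).$$

\begin{definition}
The \emph{defect} of a power function $f$ is the continuous map
$$d_f:\Gamma\times\Gamma\to\ZZ_p,\qquad d_f(g,k):=f(g^k)-f(g)-\omega(g,k).$$
\end{definition}
For fixed $k$, the defect is a power function of $g$. If $\langle g,k\rangle$ is procyclic, then $g^k=g$ and $\omega(g,k)=0$, so $d_f(g,k)=0$. Since $u$ and $v$ are homomorphisms, we also have
\begin{equation}\label{eq:cocycle}
d_f(g,lk)=d_f(g,l)+d_f(g^l,k),\qquad g,k,l\in\Gamma.
\end{equation}

\begin{theorem}\label{t:coboundary}
For every $s\geq0$ there is a power function $f$ such that all values of $d_f$ are divisible by $p^s$.
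\end{theorem}
\begin{proof}
We use induction on $s$, starting with $f=0$ for $s=0$. Suppose that $d_f$ is divisible by $p^s$, and let $c:\Gamma\times\Gamma\to\FF_p$ be the reduction of $d_f/p^s$. The function $c$ is locally constant and satisfies \eqref{eq:cocycle}, and $c(-,k)\in\PP$ for each $k$. It is enough to find $\varphi\in\PP$ such that
\begin{equation}\label{eq:goal}
\varphi(g^k)-\varphi(g)=c(g,k)\quad\text{for all }g,k\in\Gamma.
\end{equation}
Indeed, if a power function $f'$ reduces to $\varphi$, then the defect of $f-p^sf'$ is divisible by $p^{s+1}$.

We first pass to a finite set. If $c(g,k)\neq0$, then $\langle g,k\rangle$ is not procyclic, and the function $c(-,k)\in\PP$ is nonzero at $g$. So, by Proposition \ref{p:separation}, the compact set $\{(g,k):c(g,k)\neq0\}$ is covered by the open sets $\{(g,k):\psi(g^k)\neq\psi(g)\}$, $\psi\in\PP$. Choose finitely many functions $\psi$ whose sets cover it, and a finite quotient of $\Gamma$ through which these functions and $c$ factor. Let $D$ consist of all functions in $\PP$ which factor through this quotient. Then $D$ is finite-dimensional and conjugation invariant, and contains all functions $c(-,k)$. The group $\Gamma$ acts linearly on $D^*$ through a finite $p$-group, so that the evaluation map satisfies $\iota(g)\cdot k=\iota(g^k)$. By construction,
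\begin{equation}\label{eq:stabiliser}
\iota(g^k)=\iota(g)\quad\Longrightarrow\quad c(g,k)=0.
\end{equation}

The group $\FF_p^\times\times\Gamma$ acts on the finite set $\iota(\Gamma)\setminus\{0\}$. Choose representatives $\iota(g_1),\dots,\iota(g_r)$ of its orbits. Define $\Theta:D^*\to\FF_p$ by
$$\Theta\bigl(a\,\iota(g_j^{\,l})\bigr):=a\,c(g_j,l),\qquad a\in\FF_p^\times,\ l\in\Gamma,$$
and by $\Theta:=0$ at all other points. To see that this is consistent, suppose that $a\,\iota(g_j^{\,l})=a'\,\iota(g_j^{\,l'})$. Then $a/a'$ is an eigenvalue of $l^{-1}l'$ on $D^*$. This operator has $p$-power order, so $a=a'$. Now \eqref{eq:stabiliser} gives $c(g_j^{\,l},l^{-1}l')=0$, and \eqref{eq:cocycle} gives $c(g_j,l')=c(g_j,l)$.

We have $\Theta(ax)=a\Theta(x)$ for all $a$ and $x$, so $\varphi:=\Theta\circ\iota$ belongs to $\PP$ by Corollary \ref{c:homogeneous}. It remains to verify \eqref{eq:goal}. If $\iota(g)=0$, both sides vanish, because $\iota(g^k)=0$ and $c(-,k)\in D$. Otherwise $\iota(g)=a\,\iota(g_j^{\,l})$ for some $a,j,l$. Then $\iota(g^k)=a\,\iota(g_j^{\,lk})$, and
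$$\varphi(g^k)-\varphi(g)=a\bigl(c(g_j,lk)-c(g_j,l)\bigr)=a\,c(g_j^{\,l},k)=c(g,k).$$
The last equality holds since $c(-,k)\in D$.
\end{proof}

\section{Schur multipliers of large exponent}\label{sec:multipliers}
\subsection{Construction of the central extension}
\begin{proposition}\label{p:extension}
Let $f$ be a power function of level $q\geq p^s$ whose defect is divisible by $p^s$. Then there is a finite $p$-group $E$, generated by elements $x_1,y_1,x_2,y_2$, such that
\begin{enumerate}
\item the element $z:=[x_1,y_1][x_2,y_2]$ is central and has order $p^sq$;
\item the group $E/\langle z\rangle$ has exponent $q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the pro-$p$ group $\Pi$ with the underlying space $\Gamma\times\ZZ_p$ and the product
$$(g,t)(k,t'):=(gk,\ t+t'+u(g)v(k)).$$
It is a central extension of $\Gamma$ by $\ZZ_p$. From the definition we get
\begin{equation}\label{eq:conjugation}
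(g,t)^{(k,t')}=(g^k,\ t+\omega(g,k)),\qquad[(g,t),(k,t')]=([g,k],\ \omega(g,k)).
\end{equation}
Put $x_i:=(a_i,0)$ and $y_i:=(b_i,0)$. Since $\omega(a_1,b_1)=1$ and $\omega(a_2,b_2)=0$, the element $z=[x_1,y_1][x_2,y_2]$ is the generator $(1,1)$ of the central subgroup $\ZZ_p$. In particular, $x_1,y_1,x_2,y_2$ generate $\Pi$.

Apply Lemma \ref{l:levels}(1) to the functions $f,u,v$. We obtain an open normal subgroup $R\subset\Gamma$ which contains all $q$-th powers, on which $f$ is a homomorphism, and on which $u$ and $v$ are divisible by $q$. Define
$$N:=\{r\in R:\ d_f(r,k)\equiv0\pmod{p^sq}\ \text{ for all }k\in\Gamma\}.$$
Each $d_f(-,k)$ is a homomorphism on $R$, and $R$ has only finitely many homomorphisms to $\ZZ/p^sq$. Hence $N$ is an open subgroup. It is normal in $\Gamma$ by \eqref{eq:cocycle}. It contains all $q$-th powers, since $d_f(g^q,k)=q\,d_f(g,k)$. So the exponent of $\Gamma/N$ divides $q$. It is equal to $q$, because $u$ induces an epimorphism $\Gamma/N\to\ZZ/q$.

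Let $\widetilde N\subset\Pi$ be the preimage of $N$, and consider the map
$$\chi:\widetilde N\to\ZZ/p^sq,\qquad\chi(r,t):=t-f(r).$$
For $r,r'\in N$, the number $u(r)v(r')$ is divisible by $q^2$, and hence by $p^sq$. Therefore $\chi$ is a homomorphism. By \eqref{eq:conjugation},
$$\chi\bigl((r,t)^{(k,t')}\bigr)-\chi(r,t)=-d_f(r,k)=0\quad\text{in }\ZZ/p^sq.$$
So $\Ker\chi$ is an open normal subgroup of $\Pi$. Put $E:=\Pi/\Ker\chi$. Since $\chi(z)=1$, the image of $z$ generates the subgroup $\widetilde N/\Ker\chi\cong\ZZ/p^sq$. The quotient of $E$ by this subgroup is $\Gamma/N$.
\end{proof}

\begin{theorem}\label{t:main}
Let $p$ be a prime and $s\geq1$. For every sufficiently large power $q$ of $p$, there is a finite $p$-group $G$ with four generators such that $\exp G=q$ and $p^sq$ divides $\exp M(G)$.
\end{theorem}
\begin{proof}
Take $f$ from Theorem \ref{t:coboundary}. For all sufficiently large $q$, the function $f$ has level $q$ and $q\geq p^s$. Take $E$ from Proposition \ref{p:extension}, and put $G:=E/\langle z\rangle$. By Proposition \ref{p:stem}, the group $M(G)$ has a cyclic quotient of order $p^sq$.
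\end{proof}

The case $s=1$ contradicts Schur's exponent conjecture, and the case $s=2$ contradicts \eqref{eq:conjecture}.

\subsection{Other generating sets}
The first construction in the next proof is the embedding trick of B.~H.~Neumann and H.~Neumann \cite{neumann}.

\begin{corollary}\label{c:generators}
For every prime $p$, the ratio $\exp M(G)/\exp G$ is unbounded on each of the following classes:
\begin{enumerate}
\item finite $p$-groups with two generators;
\item finite $p$-groups generated by six elements of order $p$.
\end{enumerate}
\end{corollary}
\begin{proof}
For a given $s$, take $E$, $z$ and $q$ as in the proof of Theorem \ref{t:main}. Let $T$ be a finite abelian $p$-group, written additively. In the wreath product $E^T\rtimes T$, factor out the normal subgroup of all tuples $(z^{n_t})_{t\in T}$ with $\sum_tn_t=0$. The copies of $z$ in the different coordinates become a single central element $\bar z$ of order $p^sq$. The further quotient by $\bar z$ is $(E/\langle z\rangle)^T\rtimes T$, whose exponent divides $q\cdot\exp T$. So if $K$ is a subgroup with $\bar z\in[K,K]$, then $G:=K/\langle\bar z\rangle$ satisfies
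$$\exp M(G)/\exp G\geq p^s/\exp T$$
by Proposition \ref{p:stem}. We now choose $T$, independently of $s$, and $K$.

1) Let $T=\ZZ/p^4$. Let $\beta\in E^T$ have the entries $x_1,y_1,x_2,y_2$ at the positions $0,1,3,7$, and trivial entries elsewhere. Let $K$ be generated by $\beta$ and $T$. It contains the shifts $\beta_j$, where $\beta_j(t)=\beta(t+j)$. The supports of $\beta_0$ and $\beta_1$ meet only at $0$, and the same holds for $\beta_3$ and $\beta_7$. Hence $[\beta_0,\beta_1][\beta_3,\beta_7]=\bar z$.

2) Let $T=(\ZZ/p)^2$ have the basis $\sigma,\tau$, and identify $E$ with the factor at the position $0$. Let $K$ be generated by $\sigma,\sigma^{x_1},\sigma^{x_2},\tau,\tau^{y_1},\tau^{y_2}$. It contains the elements $[\sigma,x_i]$ and $[\tau,y_i]$ of $E^T$. Their entries at $0$ are $x_i$ and $y_i$. Their supports lie in $\langle\sigma\rangle$ and $\langle\tau\rangle$, so they meet only at $0$. Hence their commutator is $[x_i,y_i]$, and $\bar z\in[K,K]$.
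\end{proof}

Vaughan-Lee \cite{vl2} studied the order of $b^{-q}a^{-q}(ab)^q$ in central extensions of finite groups of exponent $q$, since it controls Moravec's bound for $\exp M(G)$. This order is unbounded as well.

\begin{corollary}
For $s\geq1$, the group $E$ of Proposition \ref{p:extension} contains elements $a,b$ such that $b^{-q}a^{-q}(ab)^q$ has order at least $p^s$.
\end{corollary}
\begin{proof}
All $q$-th powers in $E$ lie in $\langle z\rangle$. If there were no such $a,b$, the map $x\mapsto x^{p^{s-1}q}$ would be a homomorphism $E\to\langle z\rangle$. It would then kill $z\in[E,E]$, whereas $z$ has order $p^sq$.
\end{proof}

\subsection{An example and a problem}
For $s=1$, the compactness argument of Theorem \ref{t:coboundary} can be replaced with a formula.

\begin{example}
Let $p$ be odd. Let $V=\ZZ_p^4$ be the abelianisation of $\Gamma$, and let $B$ be the quotient of $\Lambda^2V$ by $\theta:=a_1\wedge b_1+a_2\wedge b_2$. Make $V\oplus B$ into a group by
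$$(x,\xi)(x',\xi'):=(x+x',\ \xi+\xi'+\tfrac12\,x\wedge x').$$
Sending the generators of $\Gamma$ to their classes in $V$, we get a homomorphism $g\mapsto(x(g),\xi(g))$. It satisfies
$$x(g^p)=px(g),\qquad\xi(g^p)=p\,\xi(g),\qquad\xi(g^k)=\xi(g)+x(g)\wedge x(k).$$
On the preimage of $pV\oplus pB$, the reduction of $\xi/p$ modulo $p$ is a homomorphism. By Lemma \ref{l:levels}(2), we have $\mu\circ\xi\in\PP_p$ for every linear form $\mu:B\to\FF_p$.

Let $L\subset V/pV$ be a line, given by linear equations $\chi_{L,1}=\chi_{L,2}=\chi_{L,3}=0$. The bivector $\theta$ is not decomposable modulo $p$, so the subspace $L\wedge(V/pV)$ embeds into $B/pB$. Choose a linear form $\mu_L$ on $B/pB$ which agrees with $\omega$ on this subspace, and put
$$\psi(g):=\sum_L\mu_L(\xi(g))\prod_{i=1}^3\bigl(1-\chi_{L,i}(x(g))^{p-1}\bigr).$$
Then $\psi(g^k)-\psi(g)\equiv\omega(g,k)\pmod p$. Indeed, both sides vanish if $x(g)\in pV$, and otherwise only the line through $x(g)$ contributes to the sum. Three applications of Proposition \ref{p:cutoff} give $\psi\in\PP_{p^7}$. By Propositions \ref{p:extension} and \ref{p:stem}, for every odd prime $p$ there is a finite group of exponent $p^7$ whose Schur multiplier has exponent at least $p^8$.
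\end{example}

Denote by $m(q)$ the largest value of $\exp M(G)$ over all finite groups $G$ of exponent $q$. It is finite by \cite{moravec}, and Theorem \ref{t:main} says that $m(p^n)/p^n\to\infty$ as $n\to\infty$. We have not obtained a useful rate of growth.

\begin{problem}
Determine the growth of $m(p^n)$. In particular, is there $\varepsilon>0$ such that $m(p^n)\geq p^{(1+\varepsilon)n}$ for all large $n$?
\end{problem}

\end{document}
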